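\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\vac}{\Omega}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\mfa}{\mathfrak{A}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\vx}{\vec{x}}
\newcommand{\vy}{\vec{y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{The mass gap and the localization of charges in QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

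\begin{abstract}
We prove that in a local quantum field theory with a mass gap, in three or more space dimensions, every positive energy representation belonging to the given vacuum is localizable in spacelike cones. Buchholz and Fredenhagen obtained such localization for representations containing an isolated mass shell. Here no particles are assumed, nor phase space conditions, duality or a stress-energy tensor. The mass gap is also necessary, so the selection criteria of Borchers and of Buchholz and Fredenhagen agree precisely in massive theories. The proof rests on a form of additivity of energy which is valid for unbounded regions. The result applies, in particular, to all states which can be prepared with a finite amount of energy.
\end{abstract}

\section{Introduction}

Borchers proposed to single out the representations of interest in particle physics by positivity of the energy \cite{Bo}. The theory of superselection sectors starts instead from localization properties of the charges \cite{DHR}. The link between the two points of view was found by Buchholz and Fredenhagen \cite{BF}. They showed that a factorial positive energy representation whose spectrum begins with an isolated mass shell cannot be distinguished from a vacuum representation in the spacelike complement of any spacelike cone. This property is the basis of the general theory of charge composition and statistics and of the construction of the gauge group \cite{BF,DR}. Their argument needs the mass shell, because it replaces the generators of translations by almost local operators on single particle states. It does not apply to a sector whose spectrum begins with a continuum, and a mass gap does not guarantee that there are any particles, as generalized free fields show. To our knowledge it has remained open whether a massive theory can have positive energy sectors with worse localization properties. (See \cite{BH,Do} for surveys.)

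A related question concerns the states which can be prepared with a finite amount of energy, that is, the weak* limits of states of bounded energy in the vacuum sector \cite{BWa}. Dybalski \cite{Dy} showed that under a sharpened nuclearity condition the vacuum is the only translation invariant state among them. He connected this fact with additivity of energy over isolated subsystems. His condition concerns translates of one bounded region. The charge of a state, however, shows itself in unbounded regions.

In this article we establish additivity of energy for unbounded regions and use it to answer both questions. We work in the following setting \cite{Haag}, with $s\geq3$ space dimensions. There is an isotonous, local net $\mco\to\mfa(\mco)$ of von Neumann algebras on a Hilbert space $\hil$, indexed by the bounded open subsets of $\real^{s+1}$. Its global $C^*$-algebra $\mfa$ is irreducible, and we write $\pi_0$ for the defining representation. Translations $\alpha_xA=A(x)$ act covariantly and are implemented by a strongly continuous group $U(x)=e^{i(Hx^0-\vec P\vx)}$ with spectrum in the closed forward lightcone $\overline V_+$. There is an invariant unit vector $\vac$, which induces the vacuum state $\om_0$. Lorentz covariance will not be used. The theory is called \emph{massive} if
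\begin{equation}\label{gap}
H\geq m\,(I-|\vac\rangle\langle\vac|)\quad\text{for some } m>0 .
\end{equation}

For an unbounded open set $\cD$ we denote by $\mfa(\cD)$ the $C^*$-algebra generated by the $\mfa(\mco)$ with $\mco\subset\cD$. For any open set $\cD$ we write $\|\varphi\|_\cD$ for the norm of a functional $\varphi$ on $\mfa(\cD)$, and $\cD'$ for the interior of the spacelike complement. We put
\[
|x|=|x^0|+|\vx|,\qquad \delta(x)=|\vx|-|x^0|,\qquad \mco_r=\{x : |x|<r\},\qquad \cD^{+r}=\cD+\mco_r ,
\]
so that $\mco_r'=\{x:\delta(x)>r\}$. A \emph{spacelike cone} is a set $\cC=a+\cK$, where $\cK=\bigcup_{\la>0}\la\mco$ and $\mco$ is a double cone whose closure is spacelike to the origin. Thus $\cK$ is an open convex cone of spacelike vectors.

The two selection criteria for a representation $\pi$ of $\mfa$ on $\hil_\pi$ read as follows.
\begin{enumerate}
\item[] \textbf{Criterion B.} $\pi$ is normal on each local algebra. Translations are implemented by a strongly continuous unitary group $U_\pi$ with spectrum in $\overline V_+$. For all $A\in\mfa$, $\pi(A(\vx))\to\om_0(A)I$ weakly as $|\vx|\to\infty$.
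\item[] \textbf{Criterion BF.} For every spacelike cone $\cC$ the restrictions of $\pi$ and $\pi_0$ to $\mfa(\cC')$ are unitarily equivalent.
\end{enumerate}
The last part of Criterion B specifies the vacuum to which $\pi$ belongs, since a net may have several. It holds for $\pi_0$, because weak limit points of $A(\vx)$ commute with $\mfa$ and are therefore scalars. Both this part and local normality are necessary for Criterion BF. Our main result is:

\begin{theorem}\label{main}
The theory is massive if and only if every irreducible representation which satisfies Criterion B also satisfies Criterion BF.
\end{theorem}

The proof follows the relative entropy between a given state and the vacuum as the region of observation changes. We show that translating and slightly thickening a region lowers this entropy at most in proportion to the energy present there. In a massive theory, a thickening by $1/m$ raises it by a definite amount whenever the state is visible in the region. The complement of a cone can be translated into itself with room left for such a thickening. Comparing the two effects bounds the visibility of the state by the energy outside the cone.

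In Sect.~2 we define the energy contained in a region, state the basic estimate and derive from it the localization of charges. Sect.~3 relates this energy to relative entropy. In Sect.~4 we bring in the mass gap and prove the basic estimate. Sect.~5 treats theories without a gap and completes the proof of Theorem \ref{main}. Sect.~6 lists what is left open, and two auxiliary proofs are given in the appendices.

\section{Additivity of Energy and its Physical Consequences}

In Sects.~2--4, $\pi$ satisfies Criterion B and $H_\pi,\vec P_\pi$ are the generators of $U_\pi$. Unless stated otherwise, $\om$ is a state given by a density matrix on $\hil_\pi$ with $\om(H_\pi)<\infty$. We write $\om(A)$ for $\om(\pi(A))$.

No energy density is available in our setting. We therefore measure the energy in a region by what can be extracted from it. As in the theory of passive states \cite{PW}, the operations may involve several copies of the system. Let $\mfa_n(\mco)$ be the $n$-fold von Neumann tensor power of $\mfa(\mco)$, and let $\om^n,\om_0^n$ be the product states. An operator $A\in\mfa_n(\mco)$ is called \emph{differentiable} if $x\to A(x)$ is continuously differentiable in norm. Its derivative at $0$ in direction $z$ is denoted $\pa_zA$.

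Let $\ell$ run through the $2s$ lightlike vectors $(1,\pm\vec e_j)$, and let $P_\ell\geq0$ be the generator of translations along $\ell$ in the representation $\pi^{\otimes n}$. A differentiable unitary $V$ preserves the domain of $P_\ell$, and
\begin{equation}\label{work}
P_\ell-V^*P_\ell V=iV^*\pa_\ell V .
\end{equation}
For an open set $\cZ$ we define the \emph{local energy}
\begin{equation}\label{locen}
\cE(\cZ)=\frac1{2s}\sum_\ell\cE_\ell(\cZ),\qquad
\cE_\ell(\cZ)=\sup\ \frac in\,\om^n(V^*\pa_\ell V)\geq0 .
\end{equation}
The supremum is over all $n$, all bounded open $\mco\subset\cZ$ and all differentiable unitaries $V\in\mfa_n(\mco)$.

\begin{lemma}\label{add}
\begin{enumerate}
\item[(a)] If $\cZ_1,\ldots,\cZ_N\subset\cZ$ have mutually spacelike closures, then $\sum_k\cE(\cZ_k)\leq\cE(\cZ)\leq\om(H_\pi)$.
\item[(b)] $\lim_{r\to\infty}\cE(\mco_r')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
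(a) By (\ref{work}), $\cE_\ell(\cZ)\leq\om(H_\pi-\vec P_\pi\vec\ell\,)$. Averaging over $\ell$ gives the second inequality. Let $V_k$ be unitaries admitted for $\cZ_k$. Passing to tensor powers does not change the quantity in (\ref{locen}), so we may assume that they all have the same $n$. By locality $V=V_1\cdots V_N$ satisfies $V^*\pa_\ell V=\sum_kV_k^*\pa_\ell V_k$. This gives the first inequality.

(b) Otherwise there is $\eps_0>0$ such that every $\mco_r'$ contains a bounded set with local energy at least $\eps_0$. We can then choose inductively infinitely many such sets with mutually spacelike closures, contradicting (a).
\end{proof}

The next theorem is our basic estimate. Its proof occupies Sects.~3 and~4.

\begin{theorem}\label{estimate}
Assume (\ref{gap}), and let $\cK$ be a spacelike cone with apex at the origin. There is a constant $\gamma$, depending only on $\cK$, such that every open set $\cD$ with $\cD+\cK\subset\cD$ satisfies
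\begin{equation}\label{basic}
\|\om-\om_0\|_\cD^2\leq\frac{\gamma}{m}\,\cE\big(\cD^{+\gamma/m}\big).
\end{equation}
\end{theorem}

Cones, wedges and complements of cones are regions of this kind. For separated regions $\cD_1,\ldots,\cD_N$ with a common constant $\gamma$, Lemma \ref{add} gives $\sum_k\|\om-\om_0\|^2_{\cD_k}\leq\gamma\,\om(H_\pi)/m$. This is a counterpart, for unbounded regions, of the square sums considered in \cite{Dy}. Some condition on the shape of $\cD$ is to be expected, since a closed shell can register a topological charge in its interior without containing any of its energy.

\begin{theorem}\label{cones}
Assume (\ref{gap}). Let $\cC=a+\cK$ be a spacelike cone, $z\in\cK$ and $\cC_t=\cC-tz$. Then:
\begin{enumerate}
\item[(a)] $\lim_{t\to\infty}\|\om-\om_0\|_{\cC_t'}=0$ for every normal state $\om$ of $\pi$.
\item[(b)] The restrictions of $\pi$ and $\pi_0$ to $\mfa(\cC')$ are quasi-equivalent.
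\item[(c)] If $\pi$ is irreducible, these restrictions are unitarily equivalent.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Since $\cC_t+\cK\subset\cC_t$, we have $\cC_t'-\cK\subset\cC_t'$. So Theorem \ref{estimate} applies with the cone $-\cK$. Given $r$, the cone $\cC_t$ contains $\mco_{r+\gamma/m}$ for large $t$, and then $(\cC_t')^{+\gamma/m}\subset\mco_r'$. For states of finite energy the claim follows from Lemma \ref{add} (b). These states are norm dense among the normal states.

The step from (a) to (b) and (c) is of a familiar type, cf.\ \cite{BF}.

(b) For $t\in\real$ let $Z_t$ be the central projection of $\pi(\mfa(\cC_t'))''$ which carries the part of $\pi|_{\mfa(\cC_t')}$ disjoint from $\pi_0|_{\mfa(\cC_t')}$. Its kernel consists of the vectors which induce $\pi_0$-normal functionals on $\mfa(\cC_t')$. A unit vector $\Phi$ with state $\om_\Phi$ satisfies $\|Z_t\Phi\|^2\leq\|\om_\Phi-\om_0\|_{\cC_t'}$. Hence $Z_t\to0$ strongly as $t\to\infty$.

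Let $t>t'$. For $x$ near $0$ we have $\cC_t'+x\subset\cC_{t'}'$, and therefore
\[
Z_t\,U_\pi(-x)\,(I-Z_{t'})=0 .
\]
By the spectrum condition the left side is the boundary value of a function analytic in a tube. So it vanishes for all $x$. Since $U_\pi(\tau z)Z_tU_\pi(-\tau z)=Z_{t-\tau}$, we obtain $Z_{t''}\leq Z_{t'}$ for all $t',t''$. Thus $Z_t$ is constant in $t$, and so it is zero.

Now exchange the roles of $\pi$ and $\pi_0$. The corresponding projection on $\hil$ is constant in $t$ by the same argument, and it annihilates $\vac$ by (a). It commutes with $\mfa$, because each bounded set lies in $\cC_t'$ for sufficiently negative $t$. So it is zero as well.

(c) Let $\Psi\in\hil_\pi$ be a non-zero vector of bounded energy, and let $\cD$ be $\cC$ or $\cC'$. Any local $A$ satisfies $A(x)\in\mfa(\cD)$ for an open set of $x$. If $\Phi$ is orthogonal to $\pi(\mfa(\cD))\Psi$, then $(\Phi|\pi(A(x))\Psi)$ vanishes on this set, and by the spectrum condition everywhere. Irreducibility gives $\Phi=0$. So $\Psi$ is cyclic and separating for $\pi(\mfa(\cC'))''$, and likewise $\vac$ for $\mfa(\cC')''$. The isomorphism provided by (b) is therefore spatial \cite[Theorem 7.2.9]{KR}.
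\end{proof}

Part (c) is the ``only if'' half of Theorem \ref{main}. In a massive theory satisfying the duality assumption of \cite{BF}, the analysis of composition and statistics given there thus covers all sectors admitted by Criterion B.

We add two consequences. Let $P_E$ be the spectral projection of $H$ for $[0,E]$. Call a state on $\mfa$ \emph{$E$-accessible} if it is a weak* limit of states given by density matrices supported in $P_E\hil$. The following fact is proved in Appendix B.

\begin{proposition}\label{access}
Every $E$-accessible state is a vector state in a representation satisfying Criterion B.
\end{proposition}

\begin{corollary}
Assume (\ref{gap}).
\begin{enumerate}
\item[(a)] Every $E$-accessible state is $\pi_0$-normal on $\mfa(\cC')$ for every spacelike cone $\cC$, and it satisfies Theorem \ref{cones} (a).
\item[(b)] There is $\kappa>0$, depending only on $s$, such that $H_\pi\geq\kappa m$ whenever $\pi$ satisfies Criterion B and is disjoint from $\pi_0$.
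\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Proposition \ref{access} and Theorem \ref{cones}. For (b) fix any $\cK$ and apply (\ref{basic}) to $\cD=\real^{s+1}$. The left side equals $4$, so $\om(H_\pi)\geq4m/\gamma$.
\end{proof}

\section{Relative Entropy and Local Energy}

The mass gap is not used in this section. For a bounded open set $\cG$ let $S(\cG)\in[0,\infty]$ be Araki's relative entropy of $\om$ with respect to $\om_0$ on $\mfa(\cG)$ \cite{OP}. It increases with $\cG$. We use it mainly through Stein's lemma and its strong converse \cite{HP,ON,JOPS}. A \emph{test} is an operator $p$ with $0\leq p\leq I$.

\begin{lemma}\label{stein}
\begin{enumerate}
\item[(a)] If $a<S(\cG)$, there are tests $p_n\in\mfa_n(\cG)$ with $\om^n(p_n)\to1$ and $\om_0^n(p_n)\leq e^{-na}$.
\item[(b)] If tests $p_n\in\mfa_n(\cG)$ satisfy $\liminf\om^n(p_n)>0$ and $\om_0^n(p_n)=O(e^{-na})$, then $S(\cG)\geq a$.
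\end{enumerate}
\end{lemma}

A proof for general von Neumann algebras is recalled in Appendix A. We also need two continuity properties of $\om$. From $|e^{iu}-1|^2\leq2|u|$ and the spectrum condition,
\begin{equation}\label{cont}
\|\om\circ\alpha_x-\om\|\leq2\,\om\big(|U_\pi(x)-I|^2\big)^{1/2}\leq\big(8|x|\,\om(H_\pi)\big)^{1/2}.
\end{equation}
For time translations, finiteness of $\om(H_\pi)$ gives $|\om(U_\pi(t))|^2=1+o(t)$. Representing $\om$ by a vector in a purification, we find for fixed $t$
\begin{equation}\label{lln}
\|\om^n\circ\alpha_{t/n}-\om^n\|\leq2\big(1-|\om(U_\pi(t/n))|^{2n}\big)^{1/2}\longrightarrow0\qquad(n\to\infty).
\end{equation}

The next lemma says that expectation values can vary only where energy is present. It is an operator version of the elementary bound on the slope of a non-negative function with bounded second derivative. It plays the role which Buchholz's estimates \cite{Bu} play in \cite{Dy}. For self-adjoint differentiable $L$ put
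\[
K(L)=\max_\ell\|[L,\pa_\ell L]\| .
\]

\begin{lemma}\label{grad}
Let $L\in\mfa_n(\mco)$ be self-adjoint and differentiable. Then for $z\in\real^{s+1}$
\[
|\om^n(\pa_zL)|^2\leq2s\,n\,K(L)\,|z|^2\,\cE(\mco).
\]
\end{lemma}

\begin{proof}
For $V=e^{i\la L}$, $\la\in\real$, we have $iV^*\pa_\ell V=-\int_0^\la e^{-iuL}(\pa_\ell L)e^{iuL}du$. The integrand differs from $\pa_\ell L$ by at most $|u|K(L)$ in norm. Hence
\[
-\la\,\om^n(\pa_\ell L)-\tfrac12\la^2K(L)\leq n\,\cE_\ell(\mco).
\]
Optimizing in $\la$ gives $\om^n(\pa_\ell L)^2\leq2nK(L)\cE_\ell(\mco)$. Now write $z=\sum_\ell c_\ell\,\ell$ with $c_\ell=z^0/(2s)+\vec z\,\vec\ell/2$. Then $\sum_\ell c_\ell^2\leq|z|^2/2$, and the Cauchy--Schwarz inequality gives the claim.
\end{proof}

To apply this to tests we have to smooth them. An ordinary smearing of $nb\,p_n$ would give $K$ of order $n^2$, which is too large. We smear with an exponential weight and then take the logarithm. This gives $K$ of order $n$.

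\begin{lemma}\label{smooth}
Let $b,d>0$, and let $p_n\in\mfa_n(\cG)$ be tests with $\om^n(p_n)\to1$. There are differentiable operators $L_n\in\mfa_n(\cG^{+d})$ such that
\begin{enumerate}
\item[(a)] $0\leq L_n\leq nb$ and $K(L_n)\leq2\pi nb/d$,
\item[(b)] $n^{-1}\om^n(L_n)\to b$,
\item[(c)] $\om_0^n(e^{L_n})\leq1+e^{nb}\,\om_0^n(p_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w(x)=e^{nb(1-|x|/d)}-1$ on $\mco_d$ and $w=0$ elsewhere. Denoting the volume of $\mco_d$ by $|\mco_d|$, we set
\[
X=I+|\mco_d|^{-1}\int w(x)\,p_n(x)\,dx,\qquad L_n=\log X .
\]
Then $I\leq X\leq e^{nb}$, and (c) follows from invariance of $\om_0$. The function $w$ is Lipschitz with compact support, so $X$ and $L_n$ are differentiable. Since $|\ell|=2$, we have $|\pa_\ell w|\leq(2nb/d)(w+1)$ on $\mco_d$. Therefore $\pm\pa_\ell X\leq(2nb/d)X$, that is
\[
\|Y\|\leq2nb/d,\qquad\text{where}\quad Y=X^{-1/2}(\pa_\ell X)X^{-1/2}.
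\]
We use the known formula for the derivative of the logarithm (see e.g.\ \cite{SBT})
\begin{equation}\label{dlog}
\pa_\ell L_n=\int_0^\infty(X+u)^{-1}(\pa_\ell X)(X+u)^{-1}du=\int\theta(\la)\,X^{i\la}YX^{-i\la}d\la ,
\end{equation}
where $\theta(\la)=\frac\pi2\cosh^{-2}(\pi\la)$. For $X$ with finite spectrum the second equality holds because the Fourier transform of $\theta$ is $(y/2)/\sinh(y/2)$. The general case follows by approximating $X$ in norm, with $\pa_\ell X$ kept fixed. The commutator with $L_n$ acts on $X^{i\la}YX^{-i\la}$ as $-i\,d/d\la$. Integrating by parts,
\[
\|[L_n,\pa_\ell L_n]\|\leq\|\theta'\|_1\|Y\|=\pi\|Y\| .
\]
This proves (a).

For (b) let $\tau=n^{-3}$, with $n$ so large that $\tau<d$. Let $\bar p_n$ be the average of $p_n(x)$ over $\mco_\tau$. By (\ref{cont}), $\|\om^n\circ\alpha_x-\om^n\|=O(n^{-1/2})$ on $\mco_\tau$, so $\om^n(\bar p_n)\to1$. Moreover
\[
X\geq I+M\bar p_n,\qquad M=(\tau/d)^{s+1}\big(e^{nb(1-\tau/d)}-1\big).
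\]
The logarithm is operator monotone and concave, so $L_n\geq\log(I+M\bar p_n)\geq\bar p_n\log(1+M)$. Since $n^{-1}\log(1+M)\to b$, (b) follows.
\end{proof}

We can now compare the entropies of translated regions. For wedges, sharp relations between energy and the shape derivative of relative entropy are known from modular theory \cite{CF,HLM}. The following inequality is cruder, but it holds for regions of any shape. It will be essential that the entropy on the right has coefficient one.

\begin{proposition}\label{transport}
Let $d>0$, $z\in\real^{s+1}$, and let $\cZ$ contain $\cG^{+d}+tz$ for $0\leq t\leq1$. Then
\[
S(\cG)\leq S(\cG^{+d}+z)+4\pi s\,\frac{|z|^2}{d}\,\cE(\cZ).
\]
\end{proposition}

\begin{proof}
Denote the last term by $\eta$. Let $a<S(\cG)$ and $b>\eta$. Take $p_n$ from Lemma \ref{stein} (a) and $L_n$ from Lemma \ref{smooth}, and put $u_n(t)=n^{-1}\om^n(L_n(tz))$. Lemma \ref{grad} gives $|u_n'(t)|^2\leq b\eta$ on $[0,1]$. Since $u_n(0)\to b$,
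\[
\liminf u_n(1)\geq b-\sqrt{b\eta}=:2\beta>0 .
\]
Let $q_n\in\mfa_n(\cG^{+d}+z)$ be the spectral projection of $L_n(z)$ for $[n\beta,\infty)$. From $u_n(1)\leq\beta+b\,\om^n(q_n)$ we get $\liminf\om^n(q_n)>0$. On the other hand $(e^{n\beta}-1)q_n\leq e^{L_n(z)}-I$, so $\om_0^n(q_n)=O(e^{-n(a-b)})$ by Lemma \ref{smooth} (c). Lemma \ref{stein} (b) yields $S(\cG^{+d}+z)\geq a-b$. Now let $a\uparrow S(\cG)$ and $b\downarrow\eta$.
\end{proof}

We also need to know that the entropy of a distant double cone is small compared with its radius. Here the dimension of space enters. We put $\eps(r)=\cE(\mco_r')$ for $r>0$ and $\eps(r)=\om(H_\pi)$ for $r\leq0$. This function is non-increasing and tends to $0$ as $r\to\infty$.

\begin{lemma}\label{capacity}
There is a constant $c$, depending only on $s$, such that every self-adjoint differentiable $L\in\mfa_n(\mco_{2\rho}+x)$ satisfies
\[
|\om^n(L)-\om_0^n(L)|^2\leq c\,\rho^2\,n\,K(L)\,\eps(\delta(x)-2\rho).
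\]
\end{lemma}

\begin{proof}
Let $u(\vy)=\om^n(L(\vy))$ and $M=2snK(L)\,\eps(\delta(x)-2\rho)$. Let $\Pi$ be the half-space $\{\vy:\vy\,\vx\geq0\}$, or any half-space through the origin if $\vx=0$. For $\vy\in\Pi$, all points of $\mco_{2\rho}+x+\vy$ satisfy $\delta(\,\cdot\,)>\delta(x)-2\rho$. These double cones have mutually spacelike closures when $\vy$ runs through a translate of the lattice $5\rho\mathbb Z^s$. By Lemmas \ref{grad} and \ref{add}, the sum of $|\nabla u|^2$ over the points of any such lattice lying in $\Pi$ is at most $M$. Hence
\begin{equation}\label{dirichlet}
\sup_\Pi|\nabla u|^2\leq M,\qquad\int_\Pi|\nabla u|^2\,d^sy\leq(5\rho)^sM .
\end{equation}
Suppose that $u(\vy)\to\om_0^n(L)$ as $|\vy|\to\infty$. We integrate along the rays in $\Pi$ and average over their directions. With $\sigma$ the area of the unit sphere, this gives
\[
|u(0)-\om_0^n(L)|\leq\frac2\sigma\int_\Pi|\vy|^{1-s}|\nabla u|\,d^sy\leq\rho\sqrt M\,\Big(1+\Big(\frac{2\cdot5^s}{\sigma(s-2)}\Big)^{1/2}\Big).
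\]
In the last step we split the integral at $|\vy|=\rho$ and applied the Cauchy--Schwarz inequality to the outer part, using $s\geq3$. This is the asserted bound.

For $n=1$ the supposition is part of Criterion B. To obtain it for all $n$, let $A\in\mfa(\mco_\rho)$ be self-adjoint with $\|A\|\leq1$. Let $A_\tau$ be its average with a smooth probability density supported in $\mco_\tau$, $\tau<\rho$. Then $K(A_\tau)$ is bounded independently of $A$. By the case $n=1$ and Lemma \ref{add} (b), $\om(A_\tau(\vy))\to\om_0(A)$ uniformly in $A$. By (\ref{cont}), $|\om(A_\tau(\vy)-A(\vy))|\leq(8\tau\om(H_\pi))^{1/2}$. As $\tau$ and $\rho$ are arbitrary, $\om\circ\alpha_{\vy}\to\om_0$ in norm on every local algebra. The same is then true of the tensor powers.
\end{proof}

\begin{proposition}\label{ball}
For all $\rho>0$ and $x\in\real^{s+1}$,
\[
S(\mco_\rho+x)\leq2\pi c\,\rho\,\eps(\delta(x)-2\rho).
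\]
In particular, $S(\cG)$ is finite for every bounded $\cG$.
\end{proposition}

\begin{proof}
Let $0<a<S(\mco_\rho+x)$. Take $p_n$ from Lemma \ref{stein} (a) and apply Lemma \ref{smooth} with $b=a$ and $d=\rho$. Then $n^{-1}\om^n(L_n)\to a$, while $0\leq\om_0^n(L_n)\leq\log\om_0^n(e^{L_n})\leq\log2$. Dividing the inequality of Lemma \ref{capacity} by $n^2$, we obtain in the limit $a^2\leq2\pi c\,\rho\,a\,\eps(\delta(x)-2\rho)$.
\end{proof}

This auxiliary bound is of the Bekenstein type. For localized and approximately localized states such bounds are known with the constant $2\pi$ \cite{Lo,HL}. We cannot use those results here, since localization is what we want to prove.

\section{Localization in Massive Theories}

We now assume (\ref{gap}) and show that the entropy grows with the region wherever the state is visible. The idea is to improve a test by smearing it in time, which removes the high energy part of its action on the vacuum. This is the mechanism behind exponential clustering, cf.\ \cite{Fr}. For $n$ copies the gap is still only $m$, so we first combine the test with a second one, which suppresses all energies below a multiple of $nm$.

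\begin{proposition}\label{growth}
For every bounded open set $\cG$,
\[
S(\cG^{+1/m})\geq S(\cG)+\frac1{640}\,\|\om-\om_0\|_\cG^2 .
\]
\end{proposition}

\begin{proof}
Let $v=\frac12\|\om-\om_0\|_\cG$, which we may assume to be positive. There is a projection $p\in\mfa(\cG)$ with $\om(p)-\om_0(p)=v$. Put $B=p-\om_0(p)I$, and let $B_i$ be its copy in the $i$-th tensor factor. Let $q_n$ be the spectral projection of $\sum_iB_i$ for $[nv/2,\infty)$. By the law of large numbers, $\om^n(q_n)\to1$.

We first show that $q_n$ is small on low energy vectors of the vacuum sector. Let $N=I-|\vac\rangle\langle\vac|$ and $0\leq\la\leq\frac12$. For a unit vector $\Phi\in\hil$ put $y=\|N\Phi\|$ and $\xi=e^{-N}\Phi$. We have $\|\xi\|^2=1-(1-e^{-2})y^2$. Since $\om_0(B)=0$ and $\|B\|\leq1$, we also have $(\xi|B\xi)\leq2y/e+y^2/e^2$. Using $e^u\leq1+u+u^2$ for $|u|\leq1$, we get
\[
\|e^{\la B}\xi\|^2\leq1-(1-2e^{-2})y^2+4\la y/e+4\la^2\leq1+5\la^2 .
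\]
Let $H_n$ be the Hamiltonian on $\hil^{\otimes n}$ and $Q_n$ its spectral projection for $[0,\nu]$, where
\[
\nu=nmv^2/80 .
\]
The operator $\sum_iN_i$ commutes with $H_n$, and by (\ref{gap}) it is at most $\nu/m$ on the range of $Q_n$. Choosing $\la=v/10$, we obtain
\begin{equation}\label{low}
\|q_nQ_n\|^2\leq e^{-\la nv}(1+5\la^2)^n\,e^{2\nu/m}\leq e^{-nv^2/40}.
\end{equation}

Next we choose the smearing function. We write $\hat g(u)=\int g(t)e^{itu}dt$. Let $\chi\geq0$ be a Schwartz function with $\int\chi=1$ and $\hat\chi$ supported in $[-\frac12,\frac12]$. Put
\[
g_n(t)=\nu\chi(\nu t)\,e^{-m\nu t^2/4}\quad\text{for }|t|<1/m,\qquad g_n(t)=0\quad\text{otherwise}.
\]
Then $\|g_n\|_1\leq1$. Without the cutoff, $\hat g_n$ would be the convolution of $\hat\chi(\,\cdot\,/\nu)$ with the normal distribution of variance $m\nu/2$. On $[\nu,\infty)$ this is bounded by the Gaussian tail $e^{-\nu/(4m)}$. The cutoff changes $\hat g_n$ by at most $e^{-\nu/(4m)}$. Hence
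\begin{equation}\label{high}
|\hat g_n(u)|\leq2e^{-nv^2/320}\quad\text{for }u\geq\nu .
\end{equation}

Now let $a<S(\cG)$, take $p_n$ from Lemma \ref{stein} (a), and define
\[
A_n=\int g_n(t)\,\alpha_t(q_np_n)\,dt\in\mfa_n(\cG^{+1/m}),
\]
where $\alpha_t$ denotes time translations. Clearly $\|A_n\|\leq1$. By (\ref{low}) and (\ref{high}),
\[
\|A_n\vac^{\otimes n}\|\leq\|\hat g_n(H_n)q_n\|\,\|p_n\vac^{\otimes n}\|\leq3\,e^{-nv^2/320}\,e^{-na/2}.
\]
On the other hand $\om^n(q_np_n)\to1$. Substituting $t=\tau/\nu$ and using (\ref{lln}) and dominated convergence, we find $\om^n(A_n)\to\int\chi=1$. Thus $A_n^*A_n$ are tests with $\om^n(A_n^*A_n)\to1$. Lemma \ref{stein} (b) gives $S(\cG^{+1/m})\geq a+v^2/160$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
Fix $z_0$ with $z_0+\overline{\mco}_3\subset\cK$, and put $d=1/m$ and $z=dz_0$. Since $\cK$ consists of spacelike vectors, $\delta(z)>3d$. The set $\cD_1=\cD-z$ satisfies
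\begin{equation}\label{geom}
\cD_1+tz\subset\cD_1\quad(t\geq0),\qquad\cD_1^{+2d}+z\subset\cD_1 .
\end{equation}
Put $\eta=4\pi s\,|z_0|^2\,m^{-1}\cE(\cD_1^{+d})$. For every bounded open $\cG\subset\cD_1$, Proposition \ref{transport} and (\ref{geom}) give
\begin{equation}\label{step}
S(\cG)\leq S(\cG^{+d}+z)+\eta,\qquad\cG^{+d}+z\subset\cD_1 .
\end{equation}
We apply this in two ways to the sets $\cG_R=\cD_1\cap\mco_R$, for large $R$.

First we iterate (\ref{step}) $k=\lceil3R/d\rceil$ times. The resulting region lies in $\mco_\rho+kz$, where $\rho=R+kd\leq4R+d$. Moreover $\delta(kz)-2\rho>kd-2R\geq R$. Proposition \ref{ball} therefore gives
\[
S(\cG_R)\leq k\eta+2\pi c\,(4R+d)\,\eps(R).
\]
Since $\eps(R)\to0$, it follows that
\begin{equation}\label{slope}
\limsup_{R\to\infty}\ S(\cG_R)/R\leq3\eta/d .
\end{equation}

Second, we apply (\ref{step}) once, and then Proposition \ref{growth} to $\cG_R^{+d}+z$. By (\ref{geom}), $\cG_R^{+2d}+z\subset\cG_{R+\Delta}$, where $\Delta=2d+|z|$. Hence
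\[
\frac1{640}\,\|\om-\om_0\|^2_{\cG_R+z}\leq S(\cG_{R+\Delta})-S(\cG_R)+\eta .
\]
All terms are finite, and the left side increases with $R$. We add these inequalities for $R,R+\Delta,\ldots,R+(J-1)\Delta$, divide by $J$ and let $J\to\infty$. By (\ref{slope}),
\[
\frac1{640}\,\|\om-\om_0\|^2_{\cG_R+z}\leq\frac{3\eta\Delta}{d}+\eta=(7+3|z_0|)\,\eta .
\]
Every bounded subset of $\cD$ lies in some $\cG_R+z$, and $\cD_1^{+d}\subset\cD^{+(1+|z_0|)/m}$. This proves (\ref{basic}) with $\gamma=2560\pi s\,|z_0|^2(7+3|z_0|)$.
\end{proof}

\section{Theories without a Mass Gap}

For the remaining half of Theorem \ref{main} we construct a cloud of infinitely many soft excitations with finite total energy. Such clouds are familiar from free massless fields \cite{KPR,DS} and were obtained for a class of interacting theories in \cite{BD}. The version below uses only the absence of a gap. In this section all double cones have the form $\mco_r+\vx$, and their distance means the distance of their bases.

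\begin{lemma}\label{soft}
Suppose that the theory is not massive. For every $j\in\mathbb N$ there are a differentiable local unitary $W$ and a local operator $C$ with $\|C\|\leq1$ such that
\[
(W\vac|HW\vac)\leq2^{-j},\qquad|\om_0(W^*CW)-\om_0(C)|>1 .
\]
Moreover, $W$ is a product of unitaries $V$ with $\|(V-I)\vac\|\leq j^{-1/2}$, localized in double cones at mutual distances at least $j$.
\end{lemma}

\begin{proof}
Since $\vac$ is cyclic and there is no gap, some self-adjoint local $A_0$ has $\om_0(A_0)=0$ and $P_{2^{-j-2}}A_0\vac\neq0$. Choose a real Schwartz function $f$ such that $A_0(f)\vac$ is non-zero and lies in $P_{2^{-j-1}}\hil$, where $A_0(f)=\int f(x)A_0(x)dx$. We approximate $f$ by real test functions of compact support and normalize. This gives a self-adjoint, differentiable local $A$ with
\[
\om_0(A)=0,\qquad\|A\vac\|=1,\qquad(A\vac|HA\vac)<2^{-j}.
\]
For $V=e^{i\la A}$ we have $\|(V-I)\vac\|\leq|\la|$ and $\om_0(V)=1-\la^2/2+O(\la^3)$. With $\pa_0$ the time derivative, we also have
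\[
(V\vac|HV\vac)=-i\,\om_0(V^*\pa_0V)=\la^2(A\vac|HA\vac)+O(\la^3).
\]
Take $\la=N^{-1/2}$ and $W=V(\vx_1)\cdots V(\vx_N)$. For spacelike separated factors the energies add, as in Lemma \ref{add}. So $(W\vac|HW\vac)\leq2^{-j}$ for large $N\geq j$. As $N\to\infty$, $\om_0(V)^N\to e^{-1/2}<2/3$. Since $V(\vx)\to\om_0(V)I$ weakly, we can choose the $\vx_k$ successively so far apart that $|\om_0(W)|<2/3$. The states induced by $W\vac$ and $\vac$ then have distance $2(1-|\om_0(W)|^2)^{1/2}>1$. Irreducibility and Kaplansky's density theorem provide $C$.
\end{proof}

\begin{proposition}
If the theory is not massive, there is an irreducible representation which satisfies Criterion B but not Criterion BF.
\end{proposition}

\begin{proof}
Let $\cC$ be a spacelike cone with apex $0$ which contains $-\vec e_1$. Take $W_j,C_j$ from Lemma \ref{soft} and translate each pair along $\vec e_1$ into a double cone $\cG_j\subset\cC'$. We arrange that $\cG_j$ has distance at least $j$ from $\mco_j$ and from all $\cG_i$ with $i<j$. Put $Y_n=W_1\cdots W_n$. For local $B$ the sequence $Y_n^*BY_n$ is eventually constant, and its limit $\pi(B)$ defines an automorphism of $\mfa$. We regard $\pi$ as a representation on $\hil$. It is irreducible and locally normal.

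Let $U_n(x)=Y_n^*U(x)Y_n$. Take $B\in\mfa(\mco_n)$, $|x|<n<n'$ and $W=W_{n+1}\cdots W_{n'}$. By locality,
\[
\big(U_{n'}(x)-U_n(x)\big)B\vac=Y_n^*Y_n(x)B(x)\,W^*\big(U(x)-I\big)W\vac .
\]
The vector $W\vac$ has mean energy at most $2^{-n}$. As in (\ref{cont}), the norm of the right side is therefore at most $\|B\|(2|x|2^{-n})^{1/2}$. So $U_n(x)$ converges strongly, locally uniformly in $x$. The limit is a strongly continuous unitary group with spectrum in $\overline V_+$, and it implements translations in $\pi$.

Let $\om=\om_0\circ\pi$, and let $B$ be local. For large $|\vx|$, $B(\vx)$ commutes with all but at most one of the factors $V$ of the $W_j$. That factor belongs to a $W_j$ with $j$ large. Hence $|\om(B(\vx))-\om_0(B)|\leq2\|B\|j^{-1/2}\to0$. Weak limit points of $\pi(B(\vx))$ are scalars by irreducibility, so Criterion B holds.

Finally, $C_j-\om_0(C_j)I\to0$ weakly on $\hil$, by locality and irreducibility. But $|\om(C_j)-\om_0(C_j)|>1$, and $C_j\in\mfa(\cC')$. So $\om$ is not $\pi_0$-normal on $\mfa(\cC')$.
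\end{proof}

Together with Theorem \ref{cones} (c), this proves Theorem \ref{main}.

\section{Conclusion and Outlook}

In three or more space dimensions, the mass gap of the vacuum alone decides whether positivity of the energy implies localization in spacelike cones. If there is a gap, a state can differ from the vacuum outside a cone only in so far as it has energy there. If there is none, infrared clouds always exist. Only locality, translation covariance, irreducibility and the spectrum condition enter in either case.

Two limitations should be stated. First, the theorem of \cite{BF} also covers particle representations in two space dimensions, and ours does not. The restriction $s\geq3$ enters the proof of Theorem \ref{estimate} only through Lemma \ref{capacity}. Propositions \ref{transport} and \ref{growth} hold in any dimension. Second, we do not show that the localized sectors contain particles. Generalized free fields make it clear that this needs further input, such as a phase space condition in the spirit of Haag and Swieca \cite{HS,Dy}. Estimate (\ref{basic}) may be useful for that problem, since it limits the number of separated regions in which a state of given energy can be seen, regardless of their size.

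\appendix

\section{Proof of Lemma \ref{stein}}

Let $\Psi$ represent $\om$ in the standard form of $\mfa(\cG)$. Let $\Delta$ be the relative modular operator for which $S(\cG)=-(\Psi|\log\Delta\,\Psi)$, and let $\mu$ be its spectral measure in $\Psi$. We have $\int\la\,d\mu(\la)\leq1$, so $-\log\la$ has a well-defined mean $S(\cG)\in[0,\infty]$. For $n$ copies the relative modular operator is $\Delta^{\otimes n}$. The variational identity underlying Kosaki's formula \cite{Ko}, \cite[Chapter 5]{OP} states that for $t>0$
\begin{align*}
G_n(t)&:=\inf_{X\in\mfa_n(\cG)}\big\{\om^n\big((I-X)^*(I-X)\big)+t\,\om_0^n(XX^*)\big\}\\
&\phantom{:}=\int\frac{t\la_1\cdots\la_n}{1+t\la_1\cdots\la_n}\,d\mu(\la_1)\cdots d\mu(\la_n).
\end{align*}
By the law of large numbers, $G_n(e^{na})\to0$ if $a<S(\cG)$, and $G_n(e^{na})\to1$ if $a>S(\cG)$.

(a) Choose $X_n$ for which the expression in braces, with $t=e^{na}$, is at most $\beta_n$, where $0<\beta_n\to0$. Let $p_n$ be the spectral projection of $X_nX_n^*$ for $[\beta_n,\infty)$. Then $\om_0^n(p_n)\leq\om_0^n(X_nX_n^*)/\beta_n\leq e^{-na}$. Also
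\[
\|(I-p_n)\Psi^{\otimes n}\|\leq\|(I-X_n)\Psi^{\otimes n}\|+\|(I-p_n)X_n\|\leq2\beta_n^{1/2}\to0 .
\]

(b) Suppose that $S(\cG)<a'<a$. Inserting $X=p_n$ gives $G_n(e^{na'})\leq1-\om^n(p_n)+o(1)$. This contradicts $G_n(e^{na'})\to1$. \qed

\section{Proof of Proposition \ref{access}}

We first record two properties of $E$-accessible states. Let $\varphi$ be a state given by a density matrix supported in $P_E\hil$. The results of Sect.~3 apply to it, with $\pi=\pi_0$.

(i) By Proposition \ref{ball} and monotonicity of relative entropy, every projection $p\in\mfa(\mco_\rho)$ satisfies
\[
\varphi(p)\log(1/\om_0(p))\leq2\pi c\,\rho E+\log2 .
\]
This inequality passes to weak* limits and implies complete additivity. So $E$-accessible states are locally normal.

(ii) Let $A$ be self-adjoint, differentiable and local, and put $u(\vx)=\varphi(A(\vx))-\om_0(A)$. The lattice argument leading to (\ref{dirichlet}), applied to all of $\real^s$, bounds $\|\nabla u\|_2$ independently of $\varphi$. Since $u$ vanishes at infinity, Sobolev's inequality bounds $u$ in $L^{2s/(s-2)}$. The functions $u$ are also uniformly Lipschitz. Both bounds therefore pass to weak* limits, and together they force the limit function to vanish at infinity. By (\ref{cont}) this extends to all $A\in\mfa$. So $\om(A(\vx))\to\om_0(A)$ for every $E$-accessible state $\om$.

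Now let $\om$ be $E$-accessible. Extend it to $B(\hil)$ as a weak* limit point of the approximating states, and let $(\hat\pi,\hat\hil,\Psi)$ be the GNS representation of the extension. Let $\hil_\pi$ be the closure of $\bigcup_{F>0}\hat\pi(P_F)\hat\hil$. It contains $\Psi$. Every unit vector in $\hat\pi(P_F)\hat\hil$ induces an $F$-accessible state, because the normal states of $B(P_F\hil)$ are weak* dense in its state space. Since $x\to U(x)P_F$ is norm continuous, the restriction $U_\pi(x)$ of $\hat\pi(U(x))$ to $\hil_\pi$ is strongly continuous and has spectrum in $\overline V_+$.

Let $A$ be local. If the Fourier transform of $f$ has compact support, then $A(f)$ has bounded energy transfer, so $\hat\pi(A(f))$ leaves $\hil_\pi$ invariant. By norm approximation the same holds for all integrable $f$. Letting $f$ tend to the delta function with shrinking supports and using (i), we see that $\hat\pi(A)$ leaves $\hil_\pi$ invariant. The resulting representation $\pi$ of $\mfa$ on $\hil_\pi$ is covariant under $U_\pi$. It is locally normal by (i), and $\pi(A(\vx))\to\om_0(A)I$ weakly by (ii) and polarization. So $\pi$ satisfies Criterion B, and $\Psi$ induces $\om$. \qed

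\end{document}
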